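\documentclass[reqno,twoside]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{{\mathcal L}^n}
\newcommand{\HH}{{\mathcal H}^{n-1}}
\newcommand{\HC}{{\mathcal H}^{n-1}_\infty}
\newcommand{\C}{{\mathcal C}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip{\bf Step #1.}}
\let\O=\Omega

\begin{document}

\title{Traces of functions of bounded deformation on rough sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

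\begin{abstract}
We determine the bounded open sets on which functions of bounded deformation have an integrable trace satisfying the Gauss--Green formula: they are the same as for functions of bounded variation. We also prove the Meyers--Ziemer trace inequality for the symmetric gradient, and show that $\mathcal H^{n-1}$-almost every point is a Lebesgue point or a jump point of a given $BD$ function. All three results rest on the domination of a $BD$ function by a $BV$ function whose norm it controls.
\end{abstract}
\maketitle

\section{Introduction}

In linearized plasticity and fracture, the energy of a displacement $u:\O\subset\Rn\to\Rn$ controls its strain $Eu=(Du+Du^T)/2$ only as a measure. The resulting space $BD(\O)$ (see \cite{ST,T,ACDM}) is strictly larger than $BV(\O;\Rn)$, by Ornstein's non-inequality \cite{O}. Lahti and Nguyen \cite{LN} recently showed that $BV$ is not even dense in it. The trace theory of $BD$ therefore needs its own proofs.

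In $BV$ that theory is complete. The open sets carrying an $L^1$ boundary trace are described by an isoperimetric condition \cite{AG1,Maz,Z}, and we call them \emph{admissible}. By the theorem of Meyers and Ziemer \cite{MZ}, a trace exists in $L^1(\mu)$ exactly when $\mu(B_r(x))\le Cr^{n-1}$ for all balls. By the Federer--Vol'pert theorem, $\HH$-almost every point is a Lebesgue point or a jump point. The proofs use the coarea formula, which is not available in $BD$.

\medskip

For $BD$, Babadjian \cite{B} proved the trace theorem, with its integration by parts formula, on Lipschitz domains, and deduced the existence of one-sided limits on rectifiable sets. Breit, Diening and Gmeineder \cite{BDG} extended the boundary result to $\mathbb C$-elliptic operators and to non-tangentially accessible domains with Ahlfors regular boundary. See \cite{DG} for higher order operators, \cite{AR} for rectifiable sets, and \cite{CM} for inequalities on arbitrary domains in which the boundary values appear on the right-hand side. Gmeineder, Rai\c t\u a and Van Schaftingen \cite{GRVS} obtained trace inequalities for measures with growth $r^{n-s}$, $s<1$. For $s=1$ they treated hyperplanes, and pointed out that the inequality for general measures was known only for full derivatives. Finally, Ambrosio, Coscia and Dal Maso \cite{ACDM} showed that the set of points which are neither Lebesgue points nor jump points of $u$ is negligible for $|Ev|$, for every $v\in BD$, and left open whether it is $\HH$-negligible.

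We show that the three $BV$ theorems hold in $BD$ without additional hypotheses. The main theorem of \cite{B} holds on a bounded open set \emph{if and only if} the set is admissible (Theorem \ref{thm:trace}). The Federer--Vol'pert theorem holds in $BD$ (Theorem \ref{thm:FV}). For every positive Borel measure $\mu$ and every $u\in BD(\Rn)$,
\begin{equation}\label{eq:MZBD}
\int_{\Rn}|u^*|\,d\mu\le C(n)\,\sup_{x,r}\frac{\mu(B_r(x))}{r^{n-1}}\;|Eu|(\Rn),
\end{equation}
where $u^*$ is the precise representative (Theorem \ref{thm:MZ}). The common source of these results is Proposition \ref{prop:major}: on an admissible set, $|u|\le w$ for some $w\in BV(\Rn)$ with $\|w\|_{BV}\le C\|u\|_{BD}$.

\medskip

Let us describe the argument. We cover each level set $\{|u|=t\}$ by balls, and pay for each ball with strain located where $|u|$ is close to $t$, so that no strain is used at too many levels. This requires a rigidity statement localized in the \emph{values} of $u$. Truncation is not allowed in $BD$, but since Hessians are symmetric,
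\begin{equation}\label{eq:entropy}
\dv\big(\nabla\Psi(u)\big)=D^2\Psi(u):Eu
\end{equation}
for all smooth $u$ and $\Psi$, and $\Psi$ may have compact support. We use \eqref{eq:entropy} as entropy identities are used for conservation laws. The compactness argument is that of the velocity averaging lemmas \cite{GLPS,PS}, combined with Murat's lemma \cite{Mu}. The balls are selected by a variant of the procedure of C\'ordoba and Fefferman \cite{CF}. Lemma \ref{lem:rigid} is related to the Korn--Poincar\'e inequalities for small jump sets \cite{CCF,CCS}, and Lemma \ref{lem:sep} to Friedrich's planar piecewise Korn inequality \cite{Fr}, although we do not use those results. Identity \eqref{eq:entropy} is specific to the symmetric gradient, and we do not settle the corresponding questions for general $\mathbb C$-elliptic operators. Our constants come from compactness and are not explicit.

\medskip

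Section \ref{sec:not} collects the notation and the known results that we use. Section \ref{sec:level} contains three lemmas on smooth vector fields. Boundary traces are treated in Section \ref{sec:trace}, and traces on arbitrary sets in Section \ref{sec:meas}.

\section{Notation}\label{sec:not}

\subsection{Vectors and matrices}
Throughout, $n\ge2$. We write $a\odot b=(a\otimes b+b\otimes a)/2$, so that
\begin{equation}\label{eq:ab}
|a||b|/\sqrt2\le|a\odot b|\le|a||b|.
\end{equation}
The operator norm of a matrix is denoted by $\|\cdot\|$. A \emph{rigid motion} is an affine map with skew-symmetric gradient. If $\alpha$ is a nonconstant affine map, each set $\{|\alpha-a|\le t\}$ lies in a slab of width $2t/\|\nabla\alpha\|$. Consequently, for any affine map $\alpha$, any ball $B$ and any $X\subset B$ with $|X|\ge c|B|$,
\begin{equation}\label{eq:aff}
\sup_B|\alpha|\le\frac{C(n,c)}{|X|}\int_X|\alpha|\,dx.
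\end{equation}

\subsection{Sets}
Balls are open, $r_B$ is the radius of $B$, and $B_r=B_r(0)$. We write $|A|=\LL(A)$. The perimeter of $F$ in an open set $O$ is $P(F;O)$, $P(F)=P(F;\Rn)$, and $\partial^*F$ is the reduced boundary. The Hausdorff content $\HC(A)$ is the infimum of $\sum_ir_{B^i}^{n-1}$ over countable covers of $A$ by balls $B^i$. It is countably subadditive, and $\HC\le C\HH$.

To finitely many balls $B^i$ of radii $r_i$ we associate the \emph{cut-off function} $\eta=\min_i\min\{1,\dist(\cdot,B^i)/r_i\}$. It vanishes on each $B^i$, equals $1$ outside $\bigcup_i2B^i$, and satisfies $|\nabla\eta|\le\sum_ir_i^{-1}1_{2B^i}$.

If $A\subset O$ are bounded open sets and $\HC(O\cap\partial A)<\theta$, there is a set $F$ with
\begin{equation}\label{eq:fill}
A\subset F\subset O,\qquad P(F;O)\le C\theta,\qquad|F\setminus A|\le C\theta\diam O.
\end{equation}
Indeed, let $N$ be the union of balls covering $O\cap\partial A$ with $\sum r_i^{n-1}<\theta$, and let $F=(A\cup N)\cap O$. Near each point of $O$, either $1_F=1$ or $1_F=1_N$, so $P(F;O)\le P(N)$.

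\subsection{Measures}
By Vitali's covering lemma, if $\sigma$ is a finite positive measure,
\begin{equation}\label{eq:vit}
\HC\Big(\bigcup\{B:\sigma(B)\ge\e r_B^{n-1}\}\Big)\le5^{n-1}\sigma(\Rn)/\e.
\end{equation}
For a positive Borel measure $\mu$ we set $\|\mu\|_*=\sup_B\mu(B)/r_B^{n-1}$. If $\|\mu\|_*<\infty$, then $\mu\ll\HH$. For $w\in BV(\Rn)$, the limit $w^*(x)$ of the averages of $w$ on $B_r(x)$ as $r\to0$ exists $\HH$-a.e., and (see \cite{MZ} or \cite[Theorem 5.12.4]{Z})
\begin{equation}\label{eq:MZ}
\int|w^*|\,d\mu\le C(n)\|\mu\|_*|Dw|(\Rn).
\end{equation}

\subsection{Functions of bounded deformation}\label{ss:BD}
The space $BD(\O)$ consists of the $u\in L^1(\O;\Rn)$ such that $Eu$ is a finite measure, with $\|u\|_{BD(\O)}=\|u\|_{L^1(\O)}+|Eu|(\O)$. A sequence converges \emph{strictly} if $u_k\to u$ in $L^1$ and $|Eu_k|(\O)\to|Eu|(\O)$. We denote by $S_u$ the set of points where $u$ has no Lebesgue limit. The jump set $J_u\subset S_u$ consists of the points where $u$ has distinct Lebesgue limits on two complementary half balls. Both are Borel sets. We use the following facts, valid for any open set $\O$ and any $u\in BD(\O)$.
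\begin{enumerate}
\item[(F1)] $u$ is a strict limit of functions in $\C^\infty(\O;\Rn)\cap BD(\O)$ \cite[Theorem 1.3]{AG2}.
\item[(F2)] For each ball $B\subset\O$ there is a rigid motion $R$ with $\|u-R\|_{L^1(B)}\le C(n)r_B|Eu|(B)$ (see \cite{T} or \cite[Theorem 3.2]{BDG}).
\item[(F3)] $|Eu|(K)=0$ if $\HH(K)=0$, and also if $K$ is a Borel subset of $\O\setminus J_u$ with $\HH(K)<\infty$ \cite[Remark 3.3 and Proposition 4.4]{ACDM}.
\item[(F4)] If $\Gamma\subset\O$ is countably $\HH$-rectifiable with unit normal $\nu$, then for $\HH$-a.e.\ $x\in\Gamma$, $u$ has Lebesgue limits $u^\pm(x)$ on the half balls $\{\pm(y-x)\cdot\nu(x)>0\}$, and $Eu\res\Gamma=(u^+-u^-)\odot\nu\,\HH\res\Gamma$ \cite[Proposition 4.1]{B}.
\end{enumerate}

\section{Level sets of smooth vector fields}\label{sec:level}

If $u$ is defined on an open set $U$, an expression such as $\{u\in V\}$ always denotes a subset of $U$. Subsequences are not relabeled.

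The first lemma says that a field with little strain in a range of values either avoids that range or is almost rigid. Let $Y$ be either $\Rn$ or $\Rn\setminus\{0\}$, and let $Y\cup\{*\}$ be its one-point compactification. We regard $u:U\to\Rn$ as a map from $\Rn$ to $Y\cup\{*\}$, equal to $*$ outside $\{u\in Y\}$. Functions with compact support in $Y$ vanish at $*$.

\begin{lem}\label{lem:rigid}
Let $B$ be a ball of radius $r$, let $\delta\ge0$, and let $u_k\in\C^\infty(U_k;\Rn)$, with $U_k$ open. Assume that for every compact set $V\subset Y$,
$$\limsup_k\HH\big(B\cap\partial U_k\cap\overline{\{u_k\in V\}}\big)\le\delta r^{n-1},$$
and that there are Borel sets $H_k$ such that
$$\HC(H_k)+\int_{(B\cap\{u_k\in V\})\setminus H_k}|Eu_k|\,dx\to0.$$
Then a subsequence converges a.e.\ in $B$ to some $u:B\to Y\cup\{*\}$. Moreover, with $C_*=C_*(n)$, either $|\{u\ne*\}|\le C_*\delta|B|$, or $|\{u\ne R\}|\le C_*\delta|B|$ for some rigid motion $R$.
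\end{lem}

\begin{proof}
{\bf Step 1.} Fix $\varphi\in\C_c^\infty(B)$ and $\Psi\in\C_c^\infty(Y;\mathbb C)$, and set $V=\supp\Psi$, $z_k=\nabla\Psi(u_k)$. We show that $\dv(\varphi z_k)$ is precompact in $H^{-1}(\Rn)$, and that
\begin{equation}\label{eq:div}
\limsup_k\Big|\int z_k\cdot\nabla\varphi\,dx\Big|\le C(n)\delta r^{n-1}\|\nabla\Psi\|_\infty\|\varphi\|_\infty.
\end{equation}

Let $Z_k=\supp\varphi\cap\overline{\{u_k\in V\}}$. Cover the compact set $Z_k\cap\partial U_k$ by finitely many balls with radii $r_i\le1/k$ and $\sum r_i^{n-1}\le C\delta r^{n-1}+o(1)$. What remains of $Z_k$ is a compact subset of $U_k$, on which $Eu_k$ is bounded. Taking enough balls from a cover of $H_k$, we may therefore add finitely many balls with $\sum r_i^{n-1}=o(1)$, so that the integral of $|Eu_k|$ over the uncovered part of $Z_k$ is $o(1)$. The cut-off function $\eta_k$ of all these balls satisfies $|\{\eta_k\ne1\}|\to0$ and $\|\nabla\eta_k\|_{L^1}\le C\delta r^{n-1}+o(1)$. The field $\varphi\eta_kz_k$ is Lipschitz with compact support in $U_k$, and by \eqref{eq:entropy},
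$$T_k:=\dv(\varphi\eta_kz_k)=\eta_kz_k\cdot\nabla\varphi+\varphi z_k\cdot\nabla\eta_k+\varphi\eta_kD^2\Psi(u_k):Eu_k.$$
Integration gives \eqref{eq:div}. Also, $T_k$ is bounded in $L^1$ and supported in $\supp\varphi$. The kernel of $J=(1-\Delta)^{-1/2}$ belongs to $L^q$ for $1<q<n/(n-1)$, so $JT_k$ is precompact in $L^q$. It is bounded in $L^4$, since $\varphi\eta_kz_k$ is, and hence it is precompact in $L^2$. As $\varphi(1-\eta_k)z_k\to0$ in $L^2$, the claim follows.

\step2 We prove convergence. Choose $\chi_j\in\C_c^\infty(Y;[0,1])$, equal to $1$ on any given compact subset of $Y$ for $j$ large, such that $\min\{1,|v|\}|\nabla\chi_j(v)|\le1/j$. Near the origin this is achieved by a logarithmic cut-off. For $\xi\in\Rn$, the function $\Psi(v)=\chi_j(v)(e^{i\xi\cdot v}-1)$ satisfies
\begin{equation}\label{eq:Psi}
|\nabla\Psi(v)-i\xi\chi_j(v)e^{i\xi\cdot v}|\le(2+|\xi|)/j.
\end{equation}
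Let $g_{k,\xi}(\zeta)$ be the Fourier transform of $\varphi\chi_j(u_k)e^{i\xi\cdot u_k}$, so that $\|g_{k,\xi}\|_{L^2}\le C$. By Step 1 and \eqref{eq:Psi},
\begin{equation}\label{eq:high}
\lim_{N\to\infty}\sup_k\Big\|\frac{\xi\cdot\zeta}{|\zeta|}g_{k,\xi}\Big\|_{L^2(|\zeta|>N)}\le C\frac{2+|\xi|}{j}.
\end{equation}
Write $\psi\in\C_c^\infty(Y)$ as $\psi(v)=\int c(\xi)e^{i\xi\cdot v}d\xi$, with $c$ a Schwartz function. For $j$ large, the Fourier transform of $\varphi\psi(u_k)$ is $\int c(\xi)g_{k,\xi}\,d\xi$. Given $\theta>0$, split this integral according to whether $|\xi\cdot\zeta|\le\theta|\zeta|$. The integral of $|c|$ over that slab is at most $C\theta$, so by Cauchy--Schwarz the first part has $L^2$ norm at most $C\sqrt\theta$. For the second part we use Minkowski's inequality, \eqref{eq:high} and dominated convergence in $\xi$. We obtain
$$\lim_{N\to\infty}\sup_k\big\|\widehat{\varphi\psi(u_k)}\big\|_{L^2(|\zeta|>N)}\le C\sqrt\theta+\frac C{\theta j},$$
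with $C$ independent of $\theta$ and $j$. Letting $j\to\infty$ and then $\theta\to0$ shows that $\varphi\psi(u_k)$ is precompact in $L^2$. Countably many $\psi$ separate the points of $Y\cup\{*\}$, so a subsequence of $(u_k)$ converges a.e.\ in $B$ to some $u$.

\step3 We identify the limit. Let $h_\xi=e^{i\xi\cdot u}$ on $\{u\ne*\}$, and $h_\xi=0$ elsewhere. Letting $k\to\infty$ and then $j\to\infty$ in \eqref{eq:div} and \eqref{eq:Psi} gives $|\xi\cdot Dh_\xi|(B)\le C\delta r^{n-1}|\xi|$. We apply this to $s\xi$, $s>0$, and divide by $s$. Since $B$ is convex,
$$\int_{B\cap(B-\xi)}|h_{s\xi}(x+\xi)-h_{s\xi}(x)|\,dx\le C\delta r^{n-1}|\xi|.$$
Call $(x,y)\in B\times B$ \emph{bad} if exactly one of $u(x),u(y)$ is $*$, or if neither is and $(u(x)-u(y))\cdot(x-y)\ne0$. If $(x,x+\xi)$ is bad, the mean of the integrand over $s\in(0,S)$ has a limit at least $1$ as $S\to\infty$. By Fatou's lemma and integration over $|\xi|<2r$, the proportion $\beta$ of bad pairs is at most $C\delta$. We may assume that $\beta$ is smaller than a dimensional constant, since otherwise the statement is trivial.

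The proportion $p$ of $B$ where $u\ne*$ satisfies $2p(1-p)\le\beta$. If $p\le1/2$, then $p\le\beta$ and we are done. Otherwise, by Chebyshev's inequality, there are affinely independent points $y_0,\dots,y_n$ with $u(y_i)\ne*$, each forming bad pairs with a proportion at most $4\beta$ of $B$. For $x$ outside a proportion $4(n+1)\beta$ of $B$ we then have $u(x)\cdot(x-y_i)=u(y_i)\cdot(x-y_i)$ for all $i$. Subtracting these equations shows that $u(x)=R(x)$ at such points, for an affine map $R$. As $\beta$ is small, $\nabla R(x-y)\cdot(x-y)=0$ on a set of pairs of positive measure. Hence $\nabla R$ is skew-symmetric.
\end{proof}

The next lemma replaces the coarea formula. Let $\lambda$ be a finite positive measure on an open set $U$, let $g:U\to\R$ be a Borel function, and let $0<\e<1$. A pair $(B,I)$, made of a ball and a nonempty bounded open interval, is \emph{$\e$-heavy} if
$$\lambda\big((B\cap\{g\in I\})\setminus H\big)\ge\e|I|r_B^{n-1}\quad\text{for every Borel set $H$ with }\HC(H)\le\e r_B^{n-1}.$$
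We denote by $G_t^\e$ the union of the balls $B$ of all $\e$-heavy pairs with $t\in I$.

\begin{lem}\label{lem:cover}
There is a measurable function $\Phi$ such that $\HC(G_t^\e)\le\Phi(t)$ for all $t$, and $\int_\R\Phi\,dt\le C(n)\e^{-2}\lambda(U)$.
\end{lem}

\begin{proof}
Fix $T>0$. By \eqref{eq:vit}, the balls of the heavy pairs with $|I|>T$ cover a set of content at most $C\lambda(U)/(\e T)$. Among the other heavy pairs, choose countably many, $(B^i,I^i)$ with radii $r_i$, whose products $Q^i=B^i\times I^i$ have the same union as those of all these pairs. Well-order them by listing first those with $T/2<|I^i|\le T$, then those with $T/4<|I^i|\le T/2$, and so on. Thus $j<i$ implies $|I^i|\le2|I^j|$.

By recursion, let $\mathcal J_i$ be the set of selected indices $j<i$ with $Q^j\cap Q^i\ne\emptyset$, and \emph{select} $i$ if $\sum_{j\in\mathcal J_i}r_j^{n-1}\le\e r_i^{n-1}$. For selected $i$, the sets
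$$(B^i\cap\{g\in I^i\})\setminus\bigcup_{j\in\mathcal J_i}B^j$$
are pairwise disjoint, and have $\lambda$-measure at least $\e|I^i|r_i^{n-1}$. Hence the sum of $|I^i|r_i^{n-1}$ over selected $i$ is at most $\lambda(U)/\e$.

Let $\sigma_t$ be the measure with a mass $r_j^{n-1}$ at the center of $B^j$ for each selected $j$ with $t\in5I^j$. Then $\int\sigma_t(\Rn)\,dt\le5\lambda(U)/\e$. Suppose that $t\in I^i$. If $i$ is selected, $\sigma_t(B^i)\ge r_i^{n-1}$. If not, note that $t\in5I^j$ for all $j\in\mathcal J_i$. Either $r_j\ge r_i$ for one such $j$, and then $B^i\subset3B^j$; or all these $B^j$ lie in $3B^i$, and then $\sigma_t(3B^i)\ge\e r_i^{n-1}$. In every case $B^i$ lies in a ball $B$ with $\sigma_t(B)\ge3^{1-n}\e r_B^{n-1}$. By \eqref{eq:vit},
$$\HC(G_t^\e)\le C\e^{-1}\sigma_t(\Rn)+C\lambda(U)/(\e T).$$
Let $\Phi(t)$ be the lower limit of the right-hand side as $T\to\infty$ along the integers, and apply Fatou's lemma.
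\end{proof}

The last lemma says that a region where the field is close to zero can be separated from the large values, at negligible cost in the interior of the domain. It will let us apply the isoperimetric condition to such a region.

\begin{lem}\label{lem:sep}
Let $U_k$ be open subsets of a fixed ball with $\sup_k\HH(\partial U_k)<\infty$, and let $u_k\in\C^\infty(U_k;\Rn)\cap\C^0(\overline{U_k};\Rn)$ satisfy $\int_{\{|u_k|<1\}}|Eu_k|\,dx\to0$. Let $D$ be a measurable set such that $|D\setminus\{|u_k|<\theta\}|\to0$ for every $\theta>0$. Then there are open sets $A_k\subset\{|u_k|<1\}$ with
$$|D\setminus A_k|+\HC(U_k\cap\partial A_k)\to0.$$
\end{lem}

\begin{proof}
{\bf Step 1.} We find a range of values which the boundary almost avoids. Choose $\sigma_k\to0$ so slowly that $\sigma_k^{-1}\int_{\{|u_k|<1\}}|Eu_k|\to0$ and $|D\setminus\{|u_k|<\sigma_k\}|\to0$. Then choose integers $K_k\to\infty$ with $K_k^{-3K_k}\ge\sigma_k$. The intervals $[\tau/K_k,\tau K_k]$, for $\tau=K_k^{-3j}$ and $1\le j\le K_k$, are disjoint. So for one of these values $\tau_k$, the field $v_k=u_k/\tau_k$ and the set $\Gamma_k=\{x\in\partial U_k:1/K_k\le|v_k(x)|\le K_k\}$ satisfy
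\begin{equation}\label{eq:gap}
\HH(\Gamma_k)+|\{1/K_k\le|v_k|\le K_k\}|\le C/K_k.
\end{equation}
Let $\lambda_k=|Ev_k|\LL\res\{|v_k|<K_k\}$ and $m_k=\lambda_k+\HH\res\Gamma_k$. Then $m_k(\Rn)\to0$, and we fix $\e_k\to0$ with $\e_k^{-3}m_k(\Rn)\to0$.

Apply Lemma \ref{lem:cover} to $\lambda_k$, $g=|v_k|$ and $\e_k$, obtaining $\Phi_k$ with $\int\Phi_k=o(\e_k)$. Divide $(0,\infty)$ into intervals of length $\e_k$. In each of them pick a level $t$ such that $|\{|v_k|=t\}|=0$ and $\Phi_k(t)$ does not exceed the mean of $\Phi_k$ on that interval. Let $\mathcal T_k$ be the set of these levels, and
$$N_k=\bigcup_{t\in\mathcal T_k}G_t^{\e_k}\cup\bigcup\{B:m_k(B)\ge\e_kr_B^{n-1}\}.$$
By \eqref{eq:vit}, $\HC(N_k)\le\e_k^{-1}\int\Phi_k+C\e_k^{-1}m_k(\Rn)\to0$.

\step2 We define $A_k$. Fix $\Lambda=\Lambda(n)>2$ such that a slab of width $4/(\Lambda-2)$ fills at most a quarter of $B_1$. Let $\psi:\R\to[0,1]$ be continuous, equal to $1$ on $[2,\Lambda]$ and to $0$ outside $(1,2\Lambda)$. Let $f_k$ be the centered maximal function of $\psi(|v_k|)1_{U_k}$. The latter function is bounded, and continuous on $U_k$. Hence $f_k$ is continuous on $U_k$, and $f_k\ge\psi(|v_k|)$ there. Set
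$$A_k=\{y\in U_k:|v_k(y)|<2,\ f_k(y)<1/2\}.$$
For $k$ large, $A_k\subset\{|u_k|<1\}$. By \eqref{eq:gap} and the weak type maximal inequality, $|D\setminus A_k|\to0$. It suffices to show that $U_k\cap\partial A_k\subset N_k$ for $k$ large.

Suppose instead that, along a subsequence, there are points $y_k\in(U_k\cap\partial A_k)\setminus N_k$. Then $f_k(y_k)\le1/2$ and $|v_k(y_k)|\le2$. Equality in the latter would give $f_k(y_k)=1$. Since $y_k\notin A_k$, it follows that
\begin{equation}\label{eq:half}
f_k(y_k)=1/2.
\end{equation}
We may assume that $|v_k(y_k)|\to\ell\in[0,2]$.

\step3 We record two consequences of $y_k\notin N_k$. They hold up to subsequences, for arbitrary radii $r_k>0$.

(a) \emph{The fields $v_k(y_k+r_k\,\cdot)$ converge a.e.\ in $\Rn$, for $Y=\Rn\setminus\{0\}$, either to $*$ or to a rigid motion $R\not\equiv0$.} Indeed, $m_k(B_{Lr_k}(y_k))<\e_k(Lr_k)^{n-1}$ for every $L$. So Lemma \ref{lem:rigid} applies in each ball $B_L$, with $\delta=0$ and $H_k=\emptyset$.

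(b) \emph{If $|a_k|\in\mathcal T_k$ has a limit in $(0,\infty)$ and $0<\varrho_k\to0$, the fields $(v_k(y_k+r_k\,\cdot)-a_k)/\varrho_k$ converge a.e.\ in $\Rn$, for $Y=\Rn$, either to $*$ or to a rigid motion.} Indeed, for every $L$, the pair made of $B_{Lr_k}(y_k)$ and $(|a_k|-L\varrho_k,|a_k|+L\varrho_k)$ is not $\e_k$-heavy. After rescaling, this gives the second hypothesis of Lemma \ref{lem:rigid}. The first holds with $\delta=0$ as in (a), because the relevant boundary points belong to $\Gamma_k$.

\step4 We claim that \emph{if $R$ is a limit in {\rm(a)} and $R(0)\ne0$, then $|R(0)|=\ell$.}

Suppose that $b=R(0)\ne0$ and $|b|\ne\ell$. Multiplying $r_k$ by factors tending slowly to $0$, we may assume that $v_k(y_k+r_k\,\cdot)\to b$ locally in measure. Choose $0<t<|b|<t'$ with $\ell\notin[t,t']$, and $t_k,t_k'\in\mathcal T_k$ converging to $t,t'$. Let $Z_k=\{v\in\Rn:t_k<|v|<t_k'\}$, and let $d_k(s)$ be the proportion of $B_s(y_k)$ where $v_k\in Z_k$. For $k$ large, the continuous function $d_k$ vanishes for small $s$, and $d_k(r_k)>1/2$. Let $s_k$ be the largest $s<r_k$ with $d_k(s)=1/2$, so that $d_k\ge1/2$ on $[s_k,r_k]$.

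For $s>0$, let $\varrho_k(s)\in[0,\infty]$ be the least $\varrho$ such that, for some $a\in\partial Z_k$, the set $\{|v_k-a|\le\varrho\}$ fills at least half of $B_s(y_k)$. It is positive, because $\{v_k\in\partial Z_k\}$ is negligible, and it is at most $2t_k'$ on $[s_k,r_k]$. Choose $\bar s_k\in[s_k,r_k]$ such that $\bar\varrho_k=\varrho_k(\bar s_k)$ satisfies
\begin{equation}\label{eq:max}
\varrho_k(s)\le2\bar\varrho_k\sqrt{s/\bar s_k}\qquad\text{for all }s\in[s_k,r_k].
\end{equation}
Let $a_k\in\partial Z_k$ realize $\varrho_k(\bar s_k)$, and set $w_k=(v_k(y_k+\bar s_k\,\cdot)-a_k)/\bar\varrho_k$. A subsequence of $(w_k)$ converges a.e.\ to a rigid motion $\bar R$. If $\bar\varrho_k\to0$, this follows from (b), since $|w_k|\le1$ on half of $B_1$. If $\bar\varrho_k$ has a positive limit, it follows from (a), since $d_k(\bar s_k)\ge1/2$.

The map $\bar R$ is constant. If $r_k/\bar s_k$ is bounded, then $v_k(y_k+\bar s_k\,\cdot)\to b$ and $\bar\varrho_k$ has a positive limit, so this is clear. If $r_k/\bar s_k\to\infty$, then \eqref{eq:max} shows that, for every $L\ge1$, $\bar R$ maps a third of $B_L$ into a ball of radius $3\sqrt L$. For large $L$ this is impossible for a nonconstant affine map.

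Put $b_k=a_k+\bar\varrho_k\bar R$. Then $(v_k(y_k+\bar s_k\,\cdot)-b_k)/\bar\varrho_k\to0$ locally in measure. Therefore, for each fixed $\kappa>0$,
$$\varrho_k(\kappa\bar s_k)=\dist(b_k,\partial Z_k)+o(\bar\varrho_k).$$
Taking $\kappa=1$ gives $\dist(b_k,\partial Z_k)/\bar\varrho_k\to1$. So, for $k$ large, $B_{\bar\varrho_k/2}(b_k)$ lies inside or outside $Z_k$, and $d_k\ne1/2$ on $[\bar s_k/9,\bar s_k]$. Thus $\bar s_k/9>s_k$, and \eqref{eq:max} gives $\varrho_k(\bar s_k/9)\le\frac23\bar\varrho_k$. But taking $\kappa=1/9$ gives $\varrho_k(\bar s_k/9)/\bar\varrho_k\to1$. This contradiction proves the claim.

\step5 We choose $r_k$ so that the limit in (a) is a nonconstant rigid motion $R$. If $\ell=0$, use \eqref{eq:half} to choose $r_k$ such that the mean of $\psi(|v_k|)1_{U_k}$ on $B_{r_k}(y_k)$ is at least $1/4$. The limit is then not $*$, so it is some $R\not\equiv0$, and $R(0)=0$ by Step 4. If $\ell>0$, choose $r_k$ by continuity so that $\{\ell/2<|v_k|<3\ell/2\}$ fills exactly half of $B_{r_k}(y_k)$. Again the limit is some $R\not\equiv0$. Were it constant, Step 4 would give $|R|\equiv\ell$, and this proportion would tend to $1$.

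In both cases $R$ is nonconstant, and $|R(0)|\le2$ by Step 4. Let $L=(\Lambda-2)/\|\nabla R\|$. Then $|R|\le\Lambda$ on $B_L$, and $\{|R|<2\}$ lies in a slab of width $4L/(\Lambda-2)$. Hence $\psi(|R|)=1$ on three quarters of $B_L$, and $\liminf_kf_k(y_k)\ge3/4$. This contradicts \eqref{eq:half}.
\end{proof}

\section{Trace on the boundary of admissible sets}\label{sec:trace}

A bounded open set $\O\subset\Rn$ is \emph{admissible} if $\HH(\partial\O)=P(\O)<\infty$ and, for some $M>0$,
\begin{equation}\label{eq:adm}
P(F)\le M\big(P(F;\O)+|F|\big)\qquad\text{for every measurable }F\subset\O.
\end{equation}
Condition \eqref{eq:adm} is the $BV$ trace inequality for characteristic functions (see \cite{AG1,Maz,Z}). Lipschitz domains, in particular balls, are admissible, and further examples are given in Remark \ref{rem:ex}.

Let $\O$ be admissible. Then $\HH\res\partial\O=|D1_\O|$. Taking $F=\O\cap B$ in \eqref{eq:adm} gives
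\begin{equation}\label{eq:A1}
\HH(\partial\O\cap B)\le M_1r_B^{n-1}\qquad\text{for every ball }B.
\end{equation}
Combining \eqref{eq:adm} with the isoperimetric inequality, and absorbing the volume term, we find $r_0>0$ and $M_2\ge1$ such that
\begin{equation}\label{eq:A2}
|F|^{\frac{n-1}n}\le M_2P(F;\O)\qquad\text{if }F\subset\O\text{ and }\diam F\le8r_0.
\end{equation}
Constants may now depend on $\O$. We set $c_0=(10nM_2)^{-n}$, which is less than $|B_1|$.

For $u\in\C^\infty(\O;\Rn)\cap BD(\O)$, heavy pairs and the sets $G_t^\e$ refer to $\lambda=|Eu|$ and $g=|u|$. Given $\tau>0$, $y\in\O$ and $r>0$, we say that $u$ is \emph{$\tau$-affine at $(y,r)$} if there is an affine map $\alpha$ such that $\varrho=r\|\nabla\alpha\|>0$ and
\begin{equation}\label{eq:taff}
|\alpha(y)-u(y)|\le\varrho,\qquad|B_r(y)\cap\{|u-\alpha|<\tau\varrho\}|\ge c_0r^n.
\end{equation}
This property passes from one scale to the next until a heavy pair is met.

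\begin{lem}\label{lem:grow}
For every sufficiently small $\tau>0$ there exists $\e\in(0,1)$ with the following property. Let $u\in\C^\infty(\O;\Rn)\cap BD(\O)$, $r\le r_0$ and $y\in\O\setminus G^\e_{|u(y)|}$. If $u$ is $\tau$-affine at $(y,r)$, then it is $\tau$-affine at $(y,2r)$.
\end{lem}

\begin{proof}
Suppose that the statement fails for $\e=k^{-2}$, with a field $u^k$ and data $y_k,r_k,\varrho_k$. Let $\O_k=(\O-y_k)/r_k$ and $u_k=(u^k(y_k+r_k\,\cdot)-u^k(y_k))/\varrho_k$. The sets $\O_k$ satisfy \eqref{eq:A1}, and they satisfy \eqref{eq:A2} for $F\subset B_4$, with the same constants. The rescaled affine maps $\alpha_k$ converge, up to a subsequence, to some $\alpha$ with $\|\nabla\alpha\|=1$ and $|\alpha(0)|\le1$. The sets $X_k=B_1\cap\{|u_k-\alpha_k|<\tau\}$ have measure at least $c_0$. The pair made of $B_{4r_k}(y_k)$ and the interval of center $|u^k(y_k)|$ and length $2k\varrho_k$ is not $k^{-2}$-heavy. Hence there are sets $H_k$ with
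\begin{equation}\label{eq:light}
\HC(H_k)+\int_{(B_4\cap\{|u_k|<k\})\setminus H_k}|Eu_k|\,dx\le C/k.
\end{equation}

\step1 We find a rigid limit on a set of positive measure. For $\kappa\le1/2$, cover $B_1$ by balls of radius $\kappa$ centered in $B_1$, with overlap at most $N=N(n)$. Let $c_1=c_0/(2N|B_2|)$, and fix $\delta>0$ with $C_*\delta\le c_1/2$. By \eqref{eq:A1}, the balls $B$ of the cover with $\HH(\partial\O_k\cap B)>\delta\kappa^{n-1}$ have total volume at most $C\kappa/\delta$. Fix $\kappa$ so that this is at most $c_0/2$. One of the other balls, $B'\subset B_{3/2}$, then satisfies $|X_k\cap B'|\ge c_1|B'|$. Up to a subsequence, $B'$ does not depend on $k$.

By Lemma \ref{lem:rigid} with $Y=\Rn$, a subsequence of $(u_k)$ converges a.e.\ in $B'$ to some $u$. We have $|u-\alpha|\le\tau$ a.e.\ on $B'\cap\limsup_kX_k$, a set of measure at least $c_1|B'|$. This excludes the first alternative of the lemma. So there is a rigid motion $R$ such that $|R-\alpha|\le\tau$ on a subset of $D=B'\cap\{u=R\}$ of measure at least $c_1|B'|/2$. By \eqref{eq:aff}, if $\tau$ is small in terms of $c_1$ and $\kappa$,
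\begin{equation}\label{eq:R}
\|\nabla R\|\ge3/4,\qquad|R(0)|\le5/4.
\end{equation}

\step2 We move away from the boundary. Fix $k$. For each integer $m$, cover $\partial\O_k\cap\overline{B_4}$ by finitely many balls meeting it, with radii $r_i\le1/m$ and $\sum r_i^{n-1}\le C$. Let $O^m$ be obtained by removing their closures from $\O_k\cap B_4$. Then $\overline{O^m}\subset\O_k$, $\HH(\partial O^m)\le C$, and $|(\O_k\cap B_4)\setminus O^m|\le C/m$. For $m$ large,
\begin{equation}\label{eq:iso}
|F|^{\frac{n-1}n}\le M_2P(F;O^m)+1/k\qquad\text{for all }F\subset O^m\cap B_3.
\end{equation}
Indeed, every compact subset of $\O_k\cap B_4$ is eventually contained in $O^m$. A sequence of counterexamples would thus have a subsequence converging in $L^1$ to a subset of $\O_k\cap B_3$, which would violate \eqref{eq:A2} by lower semicontinuity. Fix such an $m\ge k$, and write $O_k=O^m$.

Since $Eu_k$ is bounded on $O_k$, \eqref{eq:light} provides a finite union $H_k'$ of closed balls, with $\sum r_i^{n-1}\to0$, such that $U_k=O_k\setminus H_k'$ satisfies $\int_{U_k\cap\{|u_k|<k\}}|Eu_k|\to0$. Lemma \ref{lem:sep} now applies to $(u_k-R)/\tau$ on $U_k$, with the set $D$. It gives open sets $A_k\subset U_k\cap\{|u_k-R|<\tau\}$ such that $|D\setminus A_k|\to0$ and
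$$\HC(O_k\cap\partial A_k)\le\HC(U_k\cap\partial A_k)+\HC(H_k')\to0.$$
By \eqref{eq:fill}, there are sets $F_k$ with $A_k\subset F_k\subset O_k$ and $P(F_k;O_k)+|F_k\setminus A_k|\to0$.

\step3 Let $V_k(s)=|F_k\cap B_s|$. For a.e.\ $s\in(3/2,2)$, \eqref{eq:iso} gives
$$V_k(s)^{\frac{n-1}n}\le M_2V_k'(s)+M_2P(F_k;O_k)+1/k.$$
For $k$ large, $V_k(3/2)\ge|D|/2>0$. The last two terms can then be absorbed, so that $(V_k^{1/n})'\ge1/(2nM_2)$ on $(3/2,2)$. Therefore $V_k(2)\ge(4nM_2)^{-n}$, and for $k$ large
$$|B_2\cap\{|u_k-R|<\tau\}|\ge(5nM_2)^{-n}=c_02^n.$$
By \eqref{eq:R}, $\varrho=2\|\nabla R\|\ge3/2\ge|R(0)|$. Hence $u^k$ is $\tau$-affine at $(y_k,2r_k)$, a contradiction.
\end{proof}

We can now construct the $BV$ majorant.

\begin{prop}\label{prop:major}
Let $\O$ be admissible. For every $u\in BD(\O)$ there is a nonnegative $w\in BV(\Rn)$, vanishing outside $\O$, such that
$$|u|\le w\ \text{ a.e.\ in }\O,\qquad\|w\|_{BV(\Rn)}\le C(\O)\|u\|_{BD(\O)}.$$
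\end{prop}

\begin{proof}
By (F1) and compactness in $BV$, we may assume that $u$ is smooth in $\O$ and not identically zero. Let $C_0$ be the constant in \eqref{eq:aff} for $c=c_0/|B_1|$. Fix $\tau\le1/(2C_0)$ and $\e$ as in Lemma \ref{lem:grow}, and let $\Phi$ be given by Lemma \ref{lem:cover}.

\step1 We show that, for $t_0=C\|u\|_{L^1(\O)}$ with $C$ large enough, every regular value $t>t_0$ of $|u|$ satisfies $\{|u|=t\}\subset G_t^\e$.

Let $t>0$ be a regular value, and let $y\notin G^\e_t$ satisfy $|u(y)|=t$. Since $\nabla u(y)\ne0$, Taylor's formula shows that $u$ is $\tau$-affine at $(y,r)$ for small $r$. Iterating Lemma \ref{lem:grow}, this also holds for some $r\in(r_0,2r_0]$. Let $\alpha,\varrho$ be as in \eqref{eq:taff}, and let $X=B_r(y)\cap\{|u-\alpha|<\tau\varrho\}$. The number $S=\sup_{B_r(y)}|\alpha|$ is at least $\max\{\varrho,t-\varrho\}\ge t/2$. By \eqref{eq:aff},
$$S\le\frac{C_0}{|X|}\int_X|u|\,dx+C_0\tau\varrho\le\frac{C_0}{c_0r_0^n}\|u\|_{L^1(\O)}+\frac S2.$$
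Thus $t\le C\|u\|_{L^1(\O)}$, as claimed.

\step2 By Sard's theorem, for each $j\ge0$ there is a regular value $t_j\in(2^jt_0,2^{j+1}t_0)$ at which $\Phi$ does not exceed its mean on that interval. The boundary of $\{|u|>t_j\}$ in $\O$ has content at most $\Phi(t_j)$. By \eqref{eq:fill} and \eqref{eq:adm}, there are sets $F_j$ with $\{|u|>t_j\}\subset F_j\subset\O$ and
$$|F_j|+P(F_j)\le C\big(\Phi(t_j)+4^{-j}+|\{|u|>2^jt_0\}|\big).$$
The function $w=2t_01_\O+\sum_{j\ge0}2^{j+2}t_01_{F_j}$ dominates $|u|$, and
$$\|w\|_{BV(\Rn)}\le C\Big(t_0+\int\Phi\,dt+\|u\|_{L^1(\O)}\Big)\le C\|u\|_{BD(\O)}.\qedhere$$
\end{proof}

For Lipschitz domains, assertion (ii) of the next theorem is \cite[Theorem 3.2]{B}.

\begin{thm}\label{thm:trace}
For a bounded open set $\O\subset\Rn$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\O$ is admissible.
\item[(ii)] There exist a Borel field of unit vectors $\nu$ on $\partial\O$ and a continuous linear map $\gamma:BD(\O)\to L^1(\partial\O,\HH;\Rn)$ such that $\gamma(u)=u|_{\partial\O}$ for $u\in\C^0(\overline\O;\Rn)\cap BD(\O)$ and, for all $u\in BD(\O)$ and $\varphi\in\C^1(\Rn)$,
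\begin{equation}\label{eq:IPP}
\int_\O u\odot\nabla\varphi\,dx+\int_\O\varphi\,dEu=\int_{\partial\O}\varphi\,\gamma(u)\odot\nu\,d\HH.
\end{equation}
\end{enumerate}
In this case $\nu$ is the measure-theoretic outer normal, and $\gamma$ is unique and continuous under strict convergence. Moreover, for $\HH$-a.e.\ $x\in\partial\O$,
\begin{equation}\label{eq:point}
\lim_{r\to0}\frac1{r^n}\int_{B_r(x)\cap\O}|u(y)-\gamma(u)(x)|\,dy=0.
\end{equation}
\end{thm}

\begin{proof}
{\bf Step 1.} Assume (ii), and fix a unit vector $e$. Taking $u\equiv e$ shows that $\HH(\partial\O)<\infty$ and, by \eqref{eq:ab}, that $D1_\O=-\nu\HH\res\partial\O$. So $P(\O)=\HH(\partial\O)$, and $\nu$ is the outer normal. Next take $u=e1_F$, where $F\subset\O$ and $P(F;\O)<\infty$. By \eqref{eq:IPP}, $e\odot D1_F$ is a measure on $\Rn$ of mass at most $C(P(F;\O)+|F|)$. By \eqref{eq:ab}, this is \eqref{eq:adm}.

\step2 Assume (i). For $\delta\in(0,1)$ we construct a cut-off function near $\partial\O$. Consider the finite covers of $\partial\O$ by balls $B^i$ of radii $r_i\le\delta$ for which $\sum r_i^{n-1}$ is within $\delta^{n-1}$ of its infimum. Choose one with the fewest balls. Then, for every ball $B$,
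\begin{equation}\label{eq:pack}
\sum_{B^i\subset B}r_i^{n-1}\le Cr_B^{n-1}.
\end{equation}
If $r_B\le\delta$, this holds with $C=1$, since otherwise we could replace two or more balls by $B$. If $r_B>\delta$, it follows by replacing the balls $B^i\subset B$ with a fine cover of $\partial\O\cap\overline B$ and using \eqref{eq:A1}.

The measure $m_\delta=\sum_ir_i^{-1}\LL\res2B^i$ satisfies $\|m_\delta\|_*\le C$, uniformly in $\delta$. Indeed, let $B$ have radius $s$, and consider the indices such that $2B^i$ meets $B$. By \eqref{eq:pack}, those with $r_i\le s$ contribute at most $Cs^{n-1}$ to $m_\delta(B)$. For each $j\ge0$, again by \eqref{eq:pack}, at most $C$ of them satisfy $2^js<r_i\le2^{j+1}s$, and each of these contributes at most $C2^{-j}s^{n-1}$. The cut-off function $\eta_\delta$ of the cover vanishes near $\partial\O$, and satisfies $|\nabla\eta_\delta|\LL\le m_\delta$ and $|\{\eta_\delta\ne1\}|\le C\delta$.

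\step3 Let $u\in BD(\O)$, let $\bar u$ be its extension by zero, and let $w$ be given by Proposition \ref{prop:major}. By \eqref{eq:MZ},
$$|E(\eta_\delta\bar u)|(\Rn)\le|Eu|(\O)+\int w\,dm_\delta\le C\|u\|_{BD(\O)}.$$
Since $\eta_\delta\bar u\to\bar u$ in $L^1$, we get $\bar u\in BD(\Rn)$ and $|E\bar u|(\Rn)\le C\|u\|_{BD(\O)}$.

Apply (F4) to $\bar u$ on $\partial^*\O$, oriented by the outer normal $\nu$. At each point of $\partial^*\O$, the set $\O$ has density $0$ in the outer half ball and density $1$ in the inner one. Hence $\bar u^+=0$, and $\gamma(u):=\bar u^-$ satisfies \eqref{eq:point}. Since $\HH(\partial\O\setminus\partial^*\O)=0$, (F3) and (F4) give
$$E\bar u=Eu\res\O-\gamma(u)\odot\nu\,\HH\res\partial\O.$$
This is \eqref{eq:IPP}, and \eqref{eq:ab} yields $\|\gamma(u)\|_{L^1(\partial\O)}\le C\|u\|_{BD(\O)}$. Formula \eqref{eq:point} shows that $\gamma$ is linear, and that it is the restriction on continuous functions. Uniqueness follows from \eqref{eq:IPP} and \eqref{eq:ab}.

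\step4 Let $u_k\to u$ strictly, and let $\varphi\in\C_c^\infty(\O;[0,1])$. The functions $u_k-u$ and $(1-\varphi)(u_k-u)$ have the same trace, so
$$\limsup_k\|\gamma(u_k)-\gamma(u)\|_{L^1(\partial\O)}\le2C\int_\O(1-\varphi)\,d|Eu|.$$
The right-hand side tends to $0$ as $\varphi$ increases to $1$.
\end{proof}

\begin{rem}\label{rem:ex}
Admissible sets need not be John domains, hence need not be non-tangentially accessible. Let $N_j\to\infty$ be large integers. From $B_1$ remove the origin and, in each shell $\{2^{-j-1}<|x|<2^{-j}\}$, $j\ge1$, closed balls of radius $2^{-j}N_j^{-n/(n-1)}$. Center them at the points of a grid of mesh $2^{-j}/N_j$ lying at least one mesh away from the boundary of the shell. The resulting set $\O$ satisfies \eqref{eq:A1}, and the doubles of the holes are disjoint. Reflection in each hole extends $BV(\O)$ boundedly to $BV(\Rn)$, and \eqref{eq:MZ} then gives \eqref{eq:adm}. Yet the largest ball in $\O\cap B_r$ has radius $o(r)$.
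\end{rem}

\section{Traces on arbitrary sets}\label{sec:meas}

A trace on an unrectifiable set only makes sense once the function has pointwise values there. These are provided by the following form of the Federer--Vol'pert theorem.

\begin{thm}\label{thm:FV}
If $\O\subset\Rn$ is open and $u\in BD(\O)$, then $\HH(S_u\setminus J_u)=0$.
\end{thm}

\begin{proof}
Every Borel set of positive $\HH$ measure contains a compact set $K$ such that $0<\HH(K)<\infty$ and $\mu=\HH\res K$ satisfies $\|\mu\|_*<\infty$ \cite[Corollary 4.12]{Fa}. Suppose that $S_u\setminus J_u$ contains such a set $K$. By (F3), $|Eu|(K)=0$.

Let $K_\e$ be the $\e$-neighborhood of $K$, with $\e$ small, and let $u_\e(x)$ be the mean of $u$ on $B_\e(x)$. The function $u_\e$ is continuous. Averaging preserves rigid motions, so (F2) gives
$$\|u-u_\e\|_{L^1(B_\e(z))}\le C\e|Eu|(B_{2\e}(z)).$$
Summing over a cover with bounded overlap, $\|u-u_\e\|_{L^1(K_{2\e})}\le C\e|Eu|(K_{4\e})$. Take $\varphi_\e\in\C_c^\infty(K_{2\e};[0,1])$, equal to $1$ on $K_\e$, with $|\nabla\varphi_\e|\le C/\e$. Then $v_\e=\varphi_\e(u-u_\e)$ satisfies
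$$\|v_\e\|_{BD(\Rn)}\le C|Eu|(K_{4\e})\to0.$$
Apply Proposition \ref{prop:major} in a fixed ball containing the supports of the $v_\e$. We obtain $w_\e\ge|v_\e|$ with $w_\e\to0$ in $BV(\Rn)$. By \eqref{eq:MZ}, along a sequence $\e_j\to0$ we have $w_{\e_j}^*(x)\to0$ for $\mu$-a.e.\ $x\in K$. At such a point,
$$\limsup_{r\to0}\frac1{|B_r|}\int_{B_r(x)}|u(y)-u_{\e_j}(x)|\,dy\le w^*_{\e_j}(x)\to0.$$
Hence $(u_{\e_j}(x))$ is a Cauchy sequence, and its limit is a Lebesgue limit of $u$ at $x$. This contradicts $K\subset S_u$.
\end{proof}

It follows that the precise representative
$$u^*(x)=\lim_{r\to0}\frac1{|B_r(x)\cap\O|}\int_{B_r(x)\cap\O}u\,dy$$
exists $\HH$-a.e.\ in $\O$. If $\O$ is admissible, it also exists $\HH$-a.e.\ on $\partial\O$, where it equals $\gamma(u)$ by \eqref{eq:point}. We can now describe all the measures for which a trace inequality holds.

\begin{thm}\label{thm:MZ}
Let $\O$ be admissible, and let $\mu$ be a positive Borel measure on $\overline\O$. If $\|\mu\|_*<\infty$, then
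\begin{equation}\label{eq:final}
\int_{\overline\O}|u^*|\,d\mu\le C(\O)\|\mu\|_*\|u\|_{BD(\O)}\qquad\text{for all }u\in BD(\O).
\end{equation}
Conversely, if $\int|u|\,d\mu\le C\|u\|_{BD(\O)}$ for all $u\in\C^\infty(\Rn;\Rn)$, then $\|\mu\|_*<\infty$. On the whole space, \eqref{eq:MZBD} holds for every $u\in BD(\Rn)$ and every $\mu$ with $\|\mu\|_*<\infty$.
\end{thm}

\begin{proof}
Let $w$ be given by Proposition \ref{prop:major}. The set $\O$ has density at least $1/2$ at $\HH$-a.e.\ point of $\overline\O$. So $|u^*|\le2w^*$ holds $\HH$-a.e., hence $\mu$-a.e., on $\overline\O$, and \eqref{eq:final} follows from \eqref{eq:MZ}.

For the converse, test with a smooth field of modulus $1$ on $B_r(x)$, supported in $B_{2r}(x)$, with gradient at most $C/r$. This gives $\mu(B_r(x))\le C(1+\diam\O)r^{n-1}$.

Finally, rescaling \eqref{eq:final} from $B_1$ to $B_L$ gives, for $u\in BD(\Rn)$,
$$\int_{B_L}|u^*|\,d\mu\le C(n)\|\mu\|_*\big(|Eu|(\Rn)+L^{-1}\|u\|_{L^1(\Rn)}\big).$$
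Letting $L\to\infty$ proves \eqref{eq:MZBD}.
\end{proof}

\end{document}
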